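\documentclass[11pt]{article}
\usepackage[letterpaper,margin=0.95in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage{enumitem}
\setlist{itemsep=1pt,topsep=3pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\tO}{\widetilde O}
\newcommand{\E}{\mathbb E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\paragraph}[1]{\par\vspace{0.15cm}\noindent{\bf #1}:}

\title{Distributed Vizing Edge Coloring in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vizing's theorem says that every simple graph of maximum degree $\Delta$ has a
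$(\Delta+1)$-edge-coloring. We show that such a coloring can be computed
deterministically in $\poly\log n$ rounds of the $\mathsf{LOCAL}$ model, for
every $\Delta$. This improves on two lines of work:
\begin{itemize}
\item The smallest palette previously achievable in $\poly\log n$ rounds had
$\Delta+\sqrt{\Delta}\,\poly\log\Delta$ colors. Ours is the smallest that suffices
for all graphs.
\item All previous $(\Delta+1)$-edge-coloring algorithms with polylogarithmic
dependence on $n$ have at least a polynomial dependence on $\Delta$, even on
bipartite graphs. That dependence is known to be necessary for extending
arbitrary partial colorings. We show that it is not necessary for the problem itself.
\end{itemize}
For large degrees, the algorithm uses no Vizing chains. Its main step cuts a
fractional perfect matching into pieces of low diameter by means of vector balancing.
\end{abstract}

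\section{Introduction \& Related Work}

How many colors does a fast distributed algorithm need in order to color the
edges of a graph? We answer this question when ``fast'' has its customary
meaning of $\poly\log n$ rounds.

We use Linial's $\mathsf{LOCAL}$ model~\cite{Lin}. The network is a simple graph
$G=(V,E)$ whose nodes have distinct $O(\log n)$-bit identifiers and know the
number of nodes $n$ and the maximum degree $\Delta$. Neighbors exchange messages
in synchronous rounds. Neither message size nor local computation is restricted.

\subsection{Edge Coloring and Degree Splitting}

Ghaffari and Su~\cite{GS} obtained a $(2+o(1))\Delta$-edge-coloring
deterministically in $\poly\log n$ rounds, by recursively splitting the degrees
almost in half. The palette was then reduced to $2\Delta-1$ by Fischer, Ghaffari
and Kuhn~\cite{FGK}, and to $(1+o(1))\Delta$ for large $\Delta$ by Ghaffari,
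Kuhn, Maus and Uitto~\cite{GKMU}. Chang, He, Li, Pettie and Uitto~\cite{CHLPU}
reached $\Delta+\sqrt\Delta\,\poly\log\Delta$ colors with a randomized algorithm,
which can be made deterministic by~\cite{GHK,RG}.

A second line of work approaches Vizing's bound~\cite{Viz} and pays for it in
time. Su and Vu~\cite{SV} achieved $\Delta+2$ colors, and Bernshteyn~\cite{Ber}
achieved $\Delta+1$ colors, in $\poly(\Delta,\log n)$ rounds. These algorithms
extend a partial coloring by recoloring. Chang et al.~\cite{CHLPU} showed that
extending a partial $(\Delta+1)$-edge-coloring by one edge can require changes at
distance $\Omega(\Delta\log(n/\Delta))$. We get the optimal palette and
polylogarithmic time together.

\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic $\mathsf{LOCAL}$ algorithm
that computes a $(\Delta+1)$-edge-coloring of every simple $n$-node graph of
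maximum degree $\Delta$ in $O(\log^C n)$ rounds.
\end{theorem}

Some graphs, such as odd cliques, need $\Delta+1$ colors. Also, even $2\Delta-2$
colors require $\Omega(\log_\Delta n)$ deterministic rounds~\cite{CHLPU}. So only
the exponent $C$ remains to be determined. Ours is large, and we do not optimize it.

Grouping the colors reverses the reduction of~\cite{GS}, and splits the degrees
into any number of parts.

\begin{corollary}
For every $k$, the edges can be partitioned deterministically in $\poly\log n$
rounds into $k$ subgraphs of maximum degree at most $\lceil(\Delta+1)/k\rceil$.
\end{corollary}

\subsection{Other Related Work}

\paragraph{Related Work on Vizing's Theorem}
Christiansen~\cite{Chr} and Bernshteyn and Dhawan~\cite{BD} improved the
dependence on $n$ in Bernshteyn's theorem. The latter bounds are
$\poly(\Delta,\log\log n)\log^5 n$ deterministic and $\poly(\Delta)\log^2 n$
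randomized rounds. For bipartite graphs, Bourreau, Brandt and
Narayanan~\cite{BBN} recently obtained $O(f(\Delta)\log n)$ rounds with a
superpolynomial $f$, and asked how far the dependence on $\Delta$ can be reduced.
We use Bernshteyn's algorithm as a black box when $\Delta\le\poly\log n$.

\paragraph{Related Work on the Techniques}
Distributed edge coloring by repeated removal of matchings appears
in~\cite{GKMU,BBN}. Drawing color classes at random from the matching polytope
goes back to Kahn~\cite{Kahn}. Goel, Kapralov and Khanna~\cite{GKK} used cut
counting to find perfect matchings in random subgraphs of regular bipartite
graphs. Our last step absorbs a sparse leftover into a reserved bipartite graph,
following Perkovi\'c and Reed~\cite{PR} and Ferber and Jain~\cite{FJ}. The idea of
balancing short vectors and testing their sum against other short vectors
underlies the factorization bounds for discrepancy~\cite{Ban,MNT}. Trimming
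low-degree nodes from clusters, as in Lemma~\ref{lem:cores}, is also used by
Chang and Dolatabadi~\cite{CD}, with a different guarantee.

\subsection{The Method in a Nutshell}

Suppose that $G$ is regular, and give each node a \emph{half-edge} that
represents its one missing color. A $(\Delta+1)$-edge-coloring is then a
partition into perfect matchings. When the remaining graph has degree $q$, we
remove $q/\poly\log n$ perfect matchings at once. To find them locally, we first
solve the following problem.

\begin{mdframed}
\textbf{Fractional Splitting:} Start from the weight $1/q$ on every edge of a
$q$-regular graph. Change the weights so that each node still has total weight
exactly $1$, while the edges of positive weight form components of low diameter.
\end{mdframed}

We cover the graph by overlapping pieces of low diameter and let nodes commit to
one piece each. This creates errors in the total weights, which must be paid for
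with half-edges. Independent choices give errors of about $1/\sqrt q$, whereas we
can afford much less than $1/q$. Balanced choices followed by one rescaling step
bring the errors down to $(\poly\log n)/q$. We then let only the nodes in a thin
random boundary zone commit, which makes the \emph{expected} cost negligible.
Each component rounds its weights by Edmonds' theorem.

Every edge is thus removed at almost the uniform rate, and so the conditions of
Edmonds' theorem persist until the degree is polylogarithmic. A bipartite graph
reserved at the start absorbs what remains. The conditions need some slack
initially. It is absent only at near-cliques, which we color separately.

\section{Half-Edges and Near-Cliques}\label{sec:setup}

This section fixes the notation, lists the results that we use, and reduces the
problem to regular graphs with large cuts.

\paragraph{Conventions}
We assume that $n$ is large, allow it to be an upper bound on the number of
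nodes, and put
\[
L=\lceil\log_2 n\rceil,\qquad T=L^2,\qquad \eps=L^{-2},\qquad
\alpha=L^{-3},\qquad \beta=L^{-7}.
\]
We write $\tO(x)$ for a quantity of absolute value at most $xL^{O(1)}$. An
algorithm is \emph{fast} if it takes $\tO(1)$ rounds. ``W.h.p.'' means with
failure probability $e^{-\Omega(L^2)}$, which permits union bounds over
$n^{O(1)}$ events. The \emph{weak diameter} of a node set is its diameter in the
metric of $G$. A subgraph is \emph{shallow} if its components have weak diameter
$\tO(1)$. Any computation within the components of a shallow subgraph is fast.

An edge is either a \emph{full edge}, with two endpoints, or a \emph{half-edge},
with one. Each contributes $1$ to the degree of each endpoint. A \emph{perfect
matching} is a set of edges that covers every node exactly once. Let $\partial S$
be the set of edges with exactly one endpoint in $S$, \emph{including
half-edges}. For edge weights $w$, the \emph{load} $w(v)$ is the total weight at
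$v$, and $w(v,U)$ is the weight of the full edges from $v$ to $U$.

\paragraph{Known Results}
Besides standard concentration bounds and classical theorems on matchings and
flows, we use the following.

\begin{enumerate}[label=(K\arabic*)]
\item\label{k:mpx} \emph{Clustering}~\cite{MPX}. For $r\ge1$ and $0<\zeta<1$,
one can compute disjoint clusters in $O(rL^2/\zeta)$ rounds such that each node
is unclustered with probability at most $\zeta$, and w.h.p.\ the clusters have
weak diameter $O(rL^2/\zeta)$ and pairwise distance greater than $r$. (Use
exponential shifts of rate $\zeta/(2r)$, and leave a node unclustered if its two
best shifted distances differ by at most $r$.) W.h.p., $T$ independent runs with
$\zeta=1/2$ cover all nodes. We call these $T$ \emph{layers} an \emph{$r$-cover}.

\item\label{k:gs} \emph{Vector balancing}~\cite{BDGL}. A random vector $B$ is
\emph{$s$-subgaussian} if $\E e^{\ip\theta B}\le e^{s^2\|\theta\|_2^2/2}$ for all
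$\theta$. Given vectors $a_i$ with $\|a_i\|_2\le1$ and numbers $p_i\in[0,1]$, one
can sample $x_i\in\{0,1\}$ so that $\sum_i(x_i-p_i)a_i$ is $O(1)$-subgaussian.

\item\label{k:cuts} \emph{Cut counting}~\cite{KS}. If all cuts of a weighted
$n$-node graph have weight at least $\lambda>0$, then for $a\ge1$ at most
$n^{O(a)}$ cuts have weight at most $a\lambda$. This applies to the sets
$\partial S$, by joining all half-edges to one new node.

\item\label{k:edm} \emph{The matching polytope}~\cite{Edm}. Suppose that $z\ge0$,
all loads of $z$ are $1$, and $z(\partial S)\ge1$ for all $S$ of odd size. Then
there is a random perfect matching that contains each edge $e$ with probability
$z_e$. (The full edges inside an odd set $S$ weigh at most $(|S|-1)/2$, so
Edmonds' theorem applies to them. Uncovered nodes take their half-edges.)

\item\label{k:ch} \emph{Dense graphs}~\cite{CH}. A regular simple graph of even
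order $N$ and degree at least $6N/7$ can be partitioned into perfect matchings.

\item\label{k:ber} \emph{Low degrees}~\cite{Ber}. A $(\Delta+1)$-edge-coloring
can be computed deterministically in $\poly(\Delta,\log n)$ rounds.

\item\label{k:der} \emph{Derandomization}~\cite{GHK,RG}. If a locally checkable
problem has a fast randomized algorithm with failure probability at most
$n^{-2}$, then it has a fast deterministic algorithm.
\end{enumerate}

Let $G^+$ be obtained from $G$ by adding half-edges until every degree is
$\Delta+1$. A set $S$ is a \emph{near-clique} if $|S|\ge2$ and
$|\partial_{G^+}S|<1.01(\Delta+1)$. The next two lemmas are proved in
Appendix~\ref{app}.

\begin{lemma}\label{lem:reduce}
For $\Delta$ larger than an absolute constant, $(\Delta+1)$-edge-coloring
reduces, fast and w.h.p., to the same problem on a $\Delta$-regular simple graph
with at most $2n^2$ nodes and no near-clique.
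\end{lemma}

For $f\in\mathbb R^V$, let $f(e)$ be the sum of $f$ over the endpoints of $e$,
and let $\|f\|_w=\sum_e w_e|f(e)|$. The following is a signed form of Karger's
sampling theorem~\cite{Kar}.

\begin{lemma}\label{lem:sample}
Let $X_e\in\{0,1\}$ be independent with means $p_e$, where
$p(\partial S)\ge L^6$ for all $S\ne\emptyset$. W.h.p., for all $S\subseteq V$
and all $f\in\{-1,0,1\}^V$,
\[
|X(\partial S)-p(\partial S)|\le\eps\,p(\partial S),\qquad
\bigl|\|f\|_X-\|f\|_p\bigr|\le\eps\|f\|_p,\qquad
\Bigl|\sum_e(X_e-p_e)f(e)\Bigr|\le\eps\|f\|_p .
\]
\end{lemma}

In Sections~\ref{sec:frac} and~\ref{sec:color}, $G$ is $\Delta$-regular and has
no near-clique. Thus $G^+$ has one half-edge per node. The algorithm will
maintain the following property.

\begin{definition}[Robustness]
Let $H$ be a $q$-regular spanning subgraph of $G^+$, and let $W$ be the set of
nodes whose half-edge is in $H$. We call $H$ \emph{robust} if
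\begin{enumerate}[label=(R\arabic*)]
\item\label{r:cut} $|\partial_H S|\ge1.001q$ whenever $|S|\ge2$, and
\item\label{r:half} every node has at least $\beta q/3$ $H$-neighbors in $W$.
\end{enumerate}
\end{definition}

\section{Fractional Splitting}\label{sec:frac}

We now solve the fractional splitting problem on robust graphs.

\begin{theorem}\label{thm:frac}
There are a constant $c$ and a number $\Lambda=\tO(1)$, $\Lambda\ge1$, with the
following property. Given a robust graph $H$ of degree $q\ge L^c$, a fast
algorithm computes w.h.p.\ weights $0\le y_e\le\Lambda/q$ on its edges such that
\begin{enumerate}[label=(\alph*)]
\item all loads are $1$, and $y(\partial S)\ge1.001$ whenever $|S|\ge2$;
\item the support of $y$ is shallow.
\end{enumerate}
Moreover, $\E y_e\le(1+\eps)/q$ for every edge $e$, where $y$ counts as $0$ if
the algorithm fails.
\end{theorem}

\subsection{Three Subroutines}

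The first subroutine covers a graph by shallow subgraphs of large minimum degree.

\begin{lemma}\label{lem:cores}
Let $H$ be a spanning subgraph of $G^+$ in which every node has at least $a>0$
neighbors in a set $W$. A fast algorithm finds w.h.p.\ node sets
$U_1,\dots,U_T$ such that each $H[U_t]$ is shallow, each full edge of $H$ lies
inside some $U_t$, and each $v\in U_t$ has at least $a/4$ neighbors in
$U_t\cap W$.
\end{lemma}

\begin{proof}
Put $r=4L+2$ and compute a $(2r+1)$-cover. For each cluster $K$, start with all
nodes within $H$-distance $r$ of $K$. Repeatedly delete a node that has more than
$3/4$ of its $W$-neighbors outside the current set. Let $U_t$ be the union of the
final sets of layer $t$. These sets are pairwise nonadjacent, so $H[U_t]$ is
shallow, and the degree condition holds by construction.

It remains to show that no node within distance $1$ of $K$ is deleted. Let $s_i$
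be the sum of the $H[W]$-degrees of the deleted nodes of $W$ within distance $i$
of $K$. If $i<r$, more than $3/4$ of the $W$-neighbors of each such node were
deleted before it. This gives at least $3s_i/4$ distinct edges of $H[W]$ whose
endpoints are both deleted and within distance $i+1$. Hence
$s_{i+1}\ge\frac32s_i$. Since $s_r\le n^2<(3/2)^{r-2}$, we have $s_2=0$. So no
node of $W$ within distance $2$ is deleted, and therefore no node within distance
$1$ is deleted.
\end{proof}

The second subroutine makes balanced choices.

\begin{lemma}\label{lem:labels}
Suppose that each node $u$ of a set $I$ has a probability distribution
$(p_{u,t})_{t\le T}$ and vectors $(a_{u,t})_{t\le T}$ of norm at most $s$, and
that nodes at distance greater than $2$ use disjoint coordinates. A fast
algorithm picks labels $\ell(u)$ with $p_{u,\ell(u)}>0$ such that the vector
\[
B=\sum_{u\in I}\Bigl(a_{u,\ell(u)}-\sum_t p_{u,t}a_{u,t}\Bigr)
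\]
satisfies $\ip\theta B=\tO(s\|\theta\|_2)$ w.h.p., for each fixed $\theta$.
\end{lemma}

\begin{proof}
Fix a $2$-cover, assign each node to the first cluster containing it, and process
the layers in turn. Within a layer, for $t=1,\dots,T$, each unlabeled node $u$
decides whether $\ell(u)=t$. Consider the mean of $a_{u,\cdot}$ under
$p_{u,\cdot}$, conditioned on the decisions of $u$ so far. A decision
$x\in\{0,1\}$ changes this mean by $x-p$ times a vector of norm at most $2s$,
where $p=p_{u,t}/\sum_{t'\ge t}p_{u,t'}$. If $p\in\{0,1\}$, take $x=p$. Each
cluster makes its other decisions by~\ref{k:gs}, independently of the other
clusters. Clusters of one layer use disjoint coordinates, so the total change in
this step is $O(s)$-subgaussian given the past. As $B$ is the sum of $T^2$ such
changes, it is $O(Ts)$-subgaussian.
\end{proof}

The third subroutine moves small load errors onto a set $W$, and gives them all
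the same sign.

\begin{lemma}\label{lem:repair}
Let $w\ge0$ be weights on full edges, let $g\in\mathbb R^V$, and let
$W,Y\subseteq V$. Suppose that every node satisfies $w(v)\le2$,
$|w(v)-g(v)|\le\eta$ and $w(v,W)\ge\mu$, where $0<\mu\le1$. Let
$4\eta/\mu^2\le\tau\le1/2$, and obtain $w'$ as follows.
\begin{enumerate}[label=(\roman*)]
\item For each $v\notin W$, multiply the weights from $v$ to $W$ by
$1+(g(v)-w(v))/w(v,W)$.
\item Multiply by $1-\tau$ the weight of each edge that has both endpoints in $W$
and at least one in $Y$.
\end{enumerate}
Then each weight changes by a factor in $[1-\tau,1+\tau]$. We have $w'(v)=g(v)$
for $v\notin W$, and $\tau\mu/4\le g(v)-w'(v)\le3\tau$ for $v\in W\cap Y$.
\end{lemma}

\begin{proof}
The two operations act on disjoint sets of edges. The first makes the loads
outside $W$ exact, and its factors are within $\eta/\mu\le\tau\mu/4$ of $1$.
After it, the load of $v\in W$ is within $\eta+2\eta/\mu\le3\tau\mu/4$ of $g(v)$.
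The second lowers the load of $v\in W\cap Y$ by an amount between $\tau\mu$ and
$2\tau$.
\end{proof}

\subsection{Splitting Along a Boundary Zone}

We prove Theorem~\ref{thm:frac}. Take $U_1,\dots,U_T$ from Lemma~\ref{lem:cores},
with $W$ and $a=\beta q/3$ as in~\ref{r:half}. Fix a set $Z\subseteq V$, the
\emph{zone}, and let $Z_i$ be the set of nodes within $H$-distance $i$ of $Z$. We
choose $Z$ only in Step~5. The factors hidden by $\tO$ in Steps~1--4 depend
neither on $Z$ nor on $c$. We take $c$ large enough that all terms
$\tO(q^{-1/2})$ below are negligible against the inverse polylogarithmic
quantities with which they are compared. Half-edges get no weight until Step~3.

\paragraph{Step 1, Making the Zone Tripartite}
Each $v\in Z$ independently picks a uniformly random $\sigma_v$ among three unit
vectors of $\mathbb R^2$ at mutual angles of $120^\circ$. Then $\E\sigma_v=0$ and
$\E\sigma_v\sigma_v^{\mathsf T}=\frac12\mathrm{Id}$. Put $\sigma_v=0$ outside $Z$.
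Let $P_{vu}=1/q$ if $u\in Z$ is an $H$-neighbor of $v$, and $P_{vu}=0$ otherwise.
Define
\[
Q=\sum_{i=0}^{L}2^{-i}P^{i+1},\qquad \psi=Q\sigma,\qquad
\phi_v=\ip{\sigma_v}{\psi_v},\qquad
w_{uv}=\frac1q\bigl(1-\ip{\sigma_u}{\sigma_v}\bigr)(1+\phi_u+\phi_v).
\]
The factor $1-\ip{\sigma_u}{\sigma_v}$ vanishes on edges inside the three classes
of $Z$. We show that the last factor corrects the loads.

The matrix $Q$ has entries at most $2/q$ and row sums at most $2$, so its rows
have Euclidean norm at most $2/\sqrt q$. By Hoeffding's inequality, $\psi_v$ and
$(P\sigma)_v$ are $\tO(q^{-1/2})$ w.h.p. In particular, $0\le w_{uv}\le2/q$.

Next, if $h$ and $h'$ are bounded functions of mean zero on the three unit
vectors, then w.h.p.
\begin{equation}\label{eq:quad}
\sum_{u,u'\in Z}P_{vu}Q_{uu'}\,h(\sigma_u)h'(\sigma_{u'})=\tO(1/q).
\end{equation}
Indeed, the terms with $u=u'$ total $O(1/q)$. Order the nodes. The inner sums
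$\sum_{u'<u}Q_{uu'}h'(\sigma_{u'})$ are $\tO(q^{-1/2})$ w.h.p. If we stop when one
of them is larger, the terms with $u'<u$ form a martingale with at most $q$
nonzero increments, each $\tO(q^{-3/2})$. Azuma's inequality bounds it by
$\tO(1/q)$. The reverse order handles $u'>u$.

Apply~\eqref{eq:quad} with $h$ an entry of $\sigma$ or of
$\sigma\sigma^{\mathsf T}-\frac12\mathrm{Id}$, and with $h'$ an entry of
$\sigma$. This gives
\[
\sum_uP_{vu}\phi_u=\tO(1/q),\qquad
\sum_uP_{vu}\phi_u\sigma_u=\tfrac12(P\psi)_v+\tO(1/q).
\]
Every node has $q$ or $q-1$ full edges, and therefore
\begin{align*}
w(v)&=\bigl(1+O(1/q)-\ip{\sigma_v}{(P\sigma)_v}\bigr)(1+\phi_v)
 +\sum_uP_{vu}\phi_u-\Bigl\langle\sigma_v,\sum_uP_{vu}\phi_u\sigma_u\Bigr\rangle\\
&=1+\bigl\langle\sigma_v,\ \psi_v-\tfrac12(P\psi)_v-(P\sigma)_v\bigr\rangle
 +\tO(1/q)\;=\;1+\tO(1/q).
\end{align*}
The last equality holds because
$\psi-\frac12P\psi-P\sigma=-2^{-L-1}P^{L+2}\sigma$ and $q\le n$.

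\paragraph{Step 2, Committing to Labels}
Divide the weight of each full edge $e$ equally among the indices $t$ for which
$e$ lies inside $U_t$. Call the parts $w_{e,t}$, and call $t$ their \emph{type}.
From now on $w_e=\sum_tw_{e,t}$. Each node of $Z$ will receive a label. Type $t$
is \emph{open} at $v$ if $v\in U_t$ and $v$ is unlabeled or has label $t$. We
maintain three properties.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:small} $0\le w_{e,t}\le\tO(1/q)$, and $w_{e,t}=0$ unless $t$ is
open at both endpoints of $e$.
\item\label{f:load} All loads are $1+\tO(1/q)$.
\item\label{f:mass} If $t$ is open at $v$, then
$\sum_{u\in W}w_{uv,t}\ge L^{-O(1)}$.
\end{enumerate}
They hold w.h.p.\ after Step~1. For~\ref{f:mass}, a node $v\in U_t$ has at least
$\beta q/12$ neighbors $u\in U_t\cap W$, and w.h.p.\ at least half of them
satisfy $\ip{\sigma_u}{\sigma_v}\le0$.

We label the three classes of $Z$ one after another. Let $I$ be the current
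class. No edge of positive weight lies inside $I$. For $u\in I$, let
$p_{u,t}=\sum_vw_{uv,t}/w(u)$. By~\ref{f:small}--\ref{f:mass}, this is either $0$
or at least $L^{-O(1)}$. When $u$ takes label $t$, we divide its weights of type
$t$ by $p_{u,t}$ and set its other weights to $0$. This preserves the load of
$u$. Let $w'$ denote the weights after all nodes of $I$ have done so.

The labels come from Lemma~\ref{lem:labels}. The coordinates are triples
$(v,t,j)$ with $j\in\{0,1\}$. If $p_{u,t}>0$, the vector $a_{u,t}$ has the entry
$w_{uv,t}/p_{u,t}$ at $(v,t,\mathbf 1_W(u))$ for each neighbor $v$ of $u$. All
other entries are $0$. These vectors have norm $\tO(q^{-1/2})$. For $v\notin I$,
the coordinate $B_{v,t,1}$ is the change in the sum in~\ref{f:mass}. For every
$v$, the change in its load is $b_v=\sum_{t,j}B_{v,t,j}$, which is $0$ on $I$.
W.h.p.\ all coordinates of $B$ and all $b_v$ are $\tO(q^{-1/2})$.

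Now rescale, by setting $w''_{uv,t}=w'_{uv,t}(1-b_u-b_v)$. Then
\[
w''(v)=(w(v)+b_v)(1-b_v)-\sum_{u\notin I}w'_{uv}b_u
      =1+\tO(1/q)-\sum_{u\notin I}w'_{uv}b_u .
\]
If $v\notin I$, the coefficients of the last sum are the old weights $w_{uv}$. If
$v\in I$, they are $w_{uv,t}/p_{v,t}$ for one of at most $T$ values of $t$. So
the sum equals $\ip\theta B$, where $\theta$ is one of at most $T$ vectors that
were fixed before the labels were chosen, each of norm $\tO(q^{-1/2})$. By
Lemma~\ref{lem:labels}, the sum is $\tO(q^{-1/2}\cdot q^{-1/2})=\tO(1/q)$ w.h.p.
This restores~\ref{f:load}. Property~\ref{f:small} is clear. For a type that
stays open, the sum in~\ref{f:mass} drops by at most $\tO(q^{-1/2})$, so that
property persists too. Replace $w$ by $w''$ and move to the next class.

As there are only three classes, the hidden factors remain polylogarithmic. At
the end, all nodes of $Z$ have labels, and every full edge with no endpoint in
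$Z_1$ still has weight $1/q$.

\paragraph{Step 3, Making the Loads Exact}
Fix bounds $\eta=\tO(1/q)$, $\mu=L^{-O(1)}$ and $\lambda=\tO(1)$ for which
\ref{f:small}--\ref{f:mass} give $|w(v)-1|\le\eta$, $w(v,W)\ge\mu$ and
$w_e\le\lambda/(2q)$. Apply Lemma~\ref{lem:repair} with
\[
g=1,\qquad Y=Z_5,\qquad
\tau=\frac{4\eta}{\mu^2}+\frac{32\lambda}{\mu^2q}=\tO(1/q).
\]
Let $y$ be the result, and give the half-edge of each $v\in W$ the weight that
brings its load to $1$.

Operation~(i) changes only edges with an endpoint in $Z_2$. So the full edges at
a node outside $Z_3$ have weight $1/q$ before operation~(ii). Consequently, the
half-edges at $W\setminus Z_5$ have weight between $1/q$ and $1/q+\tau$. By the
lemma, those at $W\cap Z_5$ have weight between $8\lambda/(\mu q)$ and $3\tau$.
Full edges have weight at most $\lambda/q$, and $y(v,W)\ge\mu/2$ for all $v$.
Hence $0\le y_e\le\Lambda/q$ for some $\Lambda=\tO(1)$ that does not depend on
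$Z$. Also, $y_e=1/q$ unless all endpoints of $e$ are in $Z_6$.

\paragraph{Step 4, Checking the Cuts}
Suppose that some set $S$ has $|S|\ge2$ and $y(\partial S)<1.001$, and take a
smallest one. If $S$ misses $Z_3$, its edges are affected only by operation~(ii),
which moves weight from a full edge to the half-edges at both its endpoints. This
cannot lower the weight of $\partial S$. So
$y(\partial S)\ge|\partial_HS|/q\ge1.001$, a contradiction.

Otherwise, let $v\in S\cap Z_3$. We have
$y(\partial S)=y(\partial(S-v))+1-2y(v,S)$. Also $y(\partial(S-v))\ge1$, either by
minimality or because $S-v$ is a single node. Thus $y(v,S)\ge1/3$, and $v$ has at
least $q/(3\lambda)$ neighbors in $S$. One of them, say $u\in Z_4$, carries at
most $6\lambda/q\le\mu/4$ of the weight of $\partial S$. Then
$y(u,W\cap S)\ge\mu/4$, so $S$ contains at least $\mu q/(4\lambda)$ nodes of
$W\cap Z_5$. Their half-edges alone weigh at least $2$. This contradiction
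proves~(a).

\paragraph{Step 5, Choosing the Zone}
Let $r_0=\tO(1)$ bound the weak diameters of the components of the graphs
$H[U_t]$. Before Step~1, run~\ref{k:mpx} with $r=r_0+14$ and
$\zeta=\eps/\Lambda$. Let $Z$ consist of the nodes at $G$-distance greater than
$6$ from every cluster. All nodes of $Z_6$ are unclustered, and so
$\E y_e\le(1+\zeta\Lambda)/q=(1+\eps)/q$.

By~\ref{f:small}, a path inside $Z$ in the support of $y$ has a single label $t$,
and thus lies in one component of $H[U_t]$. So if a path of the support joins two
nodes outside $Z$ and has its interior in $Z$, its ends are at distance at most
$r_0+2$. They are then within distance $6$ of the same cluster. Hence each
component of the support either lies in a component of some $H[U_t]$ or lies
within distance $r_0+7$ of one cluster. This proves~(b), and with it
Theorem~\ref{thm:frac}.\qed

\section{Edge-Coloring via Fractional Splitting}\label{sec:color}

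Here we partition $G^+$ into perfect matchings. The remaining parameters are all
$\tO(1)$, and are fixed in the following order. First,
\[
\Gamma=L^6\Lambda,\qquad \rho=\frac1{\Gamma^2L^5}.
\]
Next, $q_*$ is an integer with $q_*\ge L^c$ and $\rho\beta q_*\ge L^6$. Then
\[
k_*=4q_*L^2,\qquad d=(k_*/\beta)^{10}.
\]
Finally, we assume that $\Delta\ge L^{c'}$ for a sufficiently large constant $c'$.

Section~\ref{sec:round} turns one fractional splitting into many perfect
matchings. Section~\ref{sec:reserve} sets aside a reserve,
Section~\ref{sec:lower} lowers the degree to at most $q_*$, and
Section~\ref{sec:absorb} colors the rest.

\subsection{Finding Many Disjoint Perfect Matchings}\label{sec:round}

\begin{lemma}\label{lem:round}
Let $H$ be robust of degree $q\ge q_*$, and let $k\le q/\Gamma$. A fast algorithm
finds w.h.p.\ $k$ disjoint perfect matchings of $H$. Their union $F$, taken to be
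empty on failure, satisfies $\Pr[e\in F]\le(1+4\eps)k/q$ for every edge $e$.
Moreover, $F$ is contained in a random set that includes each edge independently
with probability $\Gamma k/q$.
\end{lemma}

\begin{proof}
Compute $y$ by Theorem~\ref{thm:frac}. Each edge $e$ independently joins at most
one of $k$ samples, each with probability $L^6y_e$. The total probability is at
most $\Gamma k/q$, whatever $y$ is, and this gives the last assertion.

Fix one sample, with indicator vector $X$, and let $w=X/L^6$. We claim that
w.h.p.\ there are weights $z$ with all loads $1$ and $|z_e-w_e|\le2\eps w_e$. By
the separating hyperplane theorem, it suffices that every $f\in\mathbb R^V$
satisfy $\sum_vf_v\le\sum_ew_ef(e)+2\eps\|f\|_w$. Since $y$ has all loads $1$,
this reads
\begin{equation}\label{eq:dual}
\sum_e(y_e-w_e)f(e)\le2\eps\|f\|_w .
\end{equation}
For $f\in\{-1,0,1\}^V$, Lemma~\ref{lem:sample} bounds the left side by
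$\eps\|f\|_y\le2\eps\|f\|_w$. A general $f$ equals $\int_0^\infty f^x\,dx$, where
$f^x_v=\operatorname{sign}(f_v)\mathbf 1[|f_v|>x]$. This rounding is odd and
monotone, so $|f(e)|=\int_0^\infty|f^x(e)|\,dx$. Integrating
proves~\eqref{eq:dual}, and hence the claim.

For $|S|\ge2$, Lemma~\ref{lem:sample} also gives
$z(\partial S)\ge(1-2\eps)(1-\eps)y(\partial S)\ge1$. So each component of the
support of $y$ can find such weights on its own edges, and draw a perfect
matching by~\ref{k:edm}. The matching lies in the sample, and it contains $e$
with probability at most $(1+2\eps)\E y_e\le(1+4\eps)/q$. The $k$ samples are
disjoint and are handled in parallel.
\end{proof}

\subsection{Setting Aside a Reserve}\label{sec:reserve}

Half-edges get used up as the degree falls, so~\ref{r:half} needs a fresh supply
of them. We store this supply in regular subgraphs $A_1,\dots,A_L$, which can be
removed and put back without harming regularity. One more subgraph, $A_0$, is
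kept for the end.

\begin{lemma}\label{lem:reserve}
A fast algorithm finds w.h.p.\ disjoint node sets $W_0,\dots,W_L$, a partition
$W_0=W_{0,1}\cup\dots\cup W_{0,k_*}$, and edge-disjoint regular spanning
subgraphs $A_0,\dots,A_L$ of $G^+$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $A_i$ has degree $d_i$, where $d_0=d$ and $d_i=2$ for $i\ge1$. It contains
the half-edges of all nodes of $W_i$, and its full edges form a shallow bipartite
graph.
\item Every node has at least $\beta d/(2k_*)$ $A_0$-neighbors in each $W_{0,j}$.
\item In $H_0=G^+-\bigcup_iA_i$, we have $|\partial S|\ge1.005(\Delta+1)$ for
$|S|\ge2$, and every node has at least $(1-o(1))\beta(\Delta+1)$ neighbors in
each $W_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cores} to $G$ with $W=V$. Let $t_e$ be the number of sets
$U_t$ containing the full edge $e$. Let $m_{v,t}$ be the sum of $1/(\Delta t_e)$
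over the edges $e$ of $G[U_t]$ at $v$. Then $\sum_tm_{v,t}=1$, and
$m_{v,t}\ge1/(4T)$ for $v\in U_t$.

We make the following choices independently. Each node $v$ picks label $t$ with
probability $m_{v,t}$, and picks one of two sides uniformly. It also joins at
most one of the sets $W_0,\dots,W_L,W'_0,\dots,W'_L$: each $W_i$ with probability
$\beta$, and each $W'_i$ with probability $\alpha$. Nodes of $W_0$ pick a uniform
part $W_{0,j}$. A half-edge is \emph{marked} if its node joins a set, and a full
edge is marked with probability $1/L$. Put
\[
y_{uv}=\frac{2L}{\Delta\,t_{uv}\,m_{u,t}\,m_{v,t}}
\]
if $uv$ is marked and its endpoints have the same label $t$ and opposite sides.
Otherwise put $y_{uv}=0$. The support of $y$ is shallow and bipartite.

Given the choices of $v$, the weights at $v$ are independent, are
$\tO(1/\Delta)$, and have total expectation $1$. By Hoeffding's inequality,
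w.h.p.\ the quantities $y(v)$, $y(v,W_i)$, $y(v,W'_i)$ and $y(v,W_{0,j})$ are
within $\Delta^{-1/3}$ of $1$, $\beta$, $\alpha$ and $\beta/k_*$, respectively.
We build the graphs $A_i$ in turn, setting $y$ to $0$ on the edges already used.
This removes weight $\tO(1/\Delta)$ per node, so the estimates remain true with
error $2\Delta^{-1/3}$.

To build $A_i$, let $g=1-\mathbf 1_{W_i}/d_i$ and $w_{uv}=g(u)g(v)y_{uv}$. Then
$w(v)=g(v)\bigl(y(v)-y(v,W_i)/d_i\bigr)$. So Lemma~\ref{lem:repair} applies with
\[
W=W'_i,\qquad Y=V,\qquad \eta=2\beta/d_i,\qquad \mu=\alpha/3,\qquad
\tau=4\eta/\mu^2=72/(Ld_i).
\]
The resulting weights $d_iw'$ lie in $[0,1]$. Their loads are $d_i-1$ on $W_i$,
between $d_i-1$ and $d_i$ on $W'_i$, and $d_i$ elsewhere. Round these weights to
$\{0,1\}$ so that each single weight, each load, and each sum $d_iw'(v,W_{0,j})$
goes to its floor or its ceiling. The constrained edge sets at the nodes of one
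side form a laminar family. So the rounding exists by the integrality of flows,
and each component can compute it. Add the half-edges of the nodes of degree
$d_i-1$. The result is $A_i$, and it satisfies~(a). For $i=0$, we have
$dw'(v,W_{0,j})\ge(1-o(1))\beta d/k_*$, which gives~(b).

All edges of the graphs $A_i$ are marked, and the edges of $G^+$ are marked
independently with probability at most $1/L$. By Lemma~\ref{lem:sample}, at most
a $2/L$ fraction of each $\partial S$ is marked. As $G$ has no near-clique, this
gives the first part of~(c). The second part follows from a Chernoff bound, since
only $d+2L$ edges are removed at each node.
\end{proof}

\subsection{Lowering the Degree}\label{sec:lower}

\begin{mdframed}
\textbf{Degree Reduction:} Start with $H=H_0$, and let $q$ denote the current
degree of $H$. For $i=1,2,\dots$, run phase $i$ below. Stop as soon as
$q\le q_*$.
\begin{enumerate}
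\item Add $A_i$ to $H$, and let $\bar q$ be the new degree.
\item While $q\ge\bar q/2$, perform a \emph{step}: remove $\lfloor\rho q\rfloor$
perfect matchings from $H$, using Lemma~\ref{lem:round}.
\end{enumerate}
\end{mdframed}

Each completed phase at least halves $q-2$. So there are at most $L$ phases and
$N=O(L/\rho)$ steps. Let $H_j$ be the graph at the start of step $j$, let $q_j$
be its degree, and let $k_j=\lfloor\rho q_j\rfloor$. The sequence $q_j$ is
deterministic and nonincreasing. For the analysis, we halt the process if some
$H_j$ is not robust or if a step fails. We first show that a large family of
edges shrinks no faster than the degree does.

\begin{claim}\label{cl:survive}
Let $a\le b$ be steps. Let $s=1$, or let $s=2$ if $a$ and $b$ are in the same
phase. Let $\mathcal F$ be a family of at least $\beta q_a/2$ disjoint
$s$-element sets of edges of $H_a$, determined before step $a$. W.h.p., if $H_b$
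is reached, it contains at least $(1-o(1))(q_b/q_a)^s|\mathcal F|$ members of
$\mathcal F$.
\end{claim}

\begin{proof}
Let $X_j$ count the members contained in $H_j$, and let $Y_j=1-X_{j+1}/X_j$. By
Lemma~\ref{lem:round}, the expectation of $Y_j$ given the past is at most
$s(1+4\eps)k_j/q_j$. If $X_j\ge\beta q_j/8$, the last assertion of that lemma and
a Chernoff bound give $Y_j\le4\Gamma\rho$ w.h.p. Apply Azuma's inequality to the
variables $\min(Y_j,4\Gamma\rho)$, taken as $0$ once the process halts. Note also
that
\[
\sum_{a\le i<j}k_i/q_i\le\ln(q_a/q_j)+2L/q_*=O(L),
\]
where the term $2L/q_*$ accounts for the additions of the graphs $A_i$. So
w.h.p., as long as $X_i\ge\beta q_i/8$ for all $a\le i<j$, we have
\begin{align*}
\ln\frac{X_a}{X_j}\le\sum_{a\le i<j}(Y_i+Y_i^2)
&\le s\ln\frac{q_a}{q_j}
 +O\Bigl(\eps L+\frac L{q_*}+\Gamma\rho L\sqrt N+\Gamma^2\rho^2N\Bigr)\\
&=s\ln\frac{q_a}{q_j}+O(1/L).
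\end{align*}
If $s=2$, then $q_j\ge q_a/2$. So in both cases this bound implies
$X_j\ge\beta q_j/8$, and induction carries it to $j=b$.
\end{proof}

\begin{lemma}\label{lem:robust}
W.h.p., every $H_j$ is robust and every step succeeds.
\end{lemma}

\begin{proof}
A step on a robust graph succeeds w.h.p. By Lemmas~\ref{lem:sample}
and~\ref{lem:round}, it also removes at most a $2\Gamma\rho\le1/2$ fraction of
every $\partial S$. By~\ref{k:cuts}, a robust $H_a$ has only $n^{O(1)}$ nonempty
sets $S$ with $|\partial_{H_a}S|\le4q_a$. We may therefore assume that the
conclusion of Claim~\ref{cl:survive} holds for all these boundaries, and for the
$O(nL)$ families used below. Suppose that $H_b$ is the first graph that is not
robust.

Assume first that~\ref{r:cut} fails for a set $S$. Let $a\le b$ be the first step
with $|\partial_{H_a}S|\le4q_a$. If $a=1$, then
$|\partial_{H_a}S|\ge1.005q_a$ by Lemma~\ref{lem:reserve}(c). If $a>1$, the
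previous step removed at most half of the boundary, and so
$|\partial_{H_a}S|\ge2q_a$. In either case $a<b$, and the claim gives
$|\partial_{H_b}S|\ge(1-o(1))1.005q_b$. This is a contradiction.

For~\ref{r:half}, let $b$ belong to phase $i$, let $a$ be the first step of that
phase, and fix a node $v$. Apply the claim to the edges of $H_1$ from $v$ to
$W_i$. By Lemma~\ref{lem:reserve}(c), at least $(1-o(1))\beta q_a$ of them are in
$H_a$. The half-edges of all nodes of $W_i$ are in $H_a$ as well, because $A_i$
has just been added. Pair each of these edges $vu$ with the half-edge of $u$, and
apply the claim with $s=2$. At least
$(1-o(1))\beta q_b^2/q_a\ge\beta q_b/3$ pairs are in $H_b$. So~\ref{r:half} holds
too, and $H_b$ is robust after all.
\end{proof}

\subsection{Absorbing the Remaining Edges}\label{sec:absorb}

Suppose that the full edges of a regular subgraph of $G^+$ form a shallow
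bipartite graph. Then the subgraph can be partitioned into perfect matchings
fast: each component colors its full edges by K\H{o}nig's theorem, and each
half-edge takes the color missing at its node. We reduce to this case.

\begin{lemma}\label{lem:absorb}
Let $H$ be any $r$-regular spanning subgraph of $G^+$ that is edge-disjoint from
$A_0$, with $1\le r\le q_*$. A fast algorithm partitions $H\cup A_0$ into perfect
matchings w.h.p.
\end{lemma}

\begin{proof}
We first color $H$ so that each color covers all nodes with the same probability.
Run $L^2$ independent trials, each with its own palette of $4q_*$ colors. In
every trial, every edge of $H$ picks a uniform color. A full edge competes with
its $2r-2$ adjacent edges. A half-edge competes with its $r-1$ adjacent edges and
with $r-1$ private dummy edges, which also pick colors. An edge wins the trial if
no competitor picks its color. This has probability
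$\pi=(1-1/(4q_*))^{2r-2}\ge1/2$. Each edge keeps the color of its first win.

W.h.p.\ this partitions $H$ into matchings $M_1,\dots,M_{k_*}$. If color $j$
belongs to trial $i$, then $M_j$ covers each node with probability
$\theta_j=r(1-\pi)^{i-1}\pi/(4q_*)\le1/4$. For nodes at pairwise $H$-distance at
least $4$, these events are independent. So any fixed set $X$ of at most $d$
nodes splits into $O(q_*^3)$ groups of independent events, and w.h.p.\ $M_j$
covers $\theta_j|X|\pm O(q_*^3L\sqrt d)$ of its nodes. We apply this to the
$A_0$-neighborhood of each node, and to its intersection with $W_{0,j}$.

For $j=1,\dots,k_*$ in turn, we extend $M_j$ to a perfect matching by unused
edges of $A_0$. Let $J$ be the graph of the unused full edges of $A_0$ on the
nodes that $M_j$ does not cover. Put $\xi=\beta d/(10k_*)$. By the choice of $d$,
we have $q_*^3L\sqrt d+k_*=o(\xi)$. So all degrees of $J$ are within $\xi$ of
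$(1-\theta_j)d$. Also, by Lemma~\ref{lem:reserve}(b), every node of $J$ has at
least $\frac34\cdot\frac{\beta d}{2k_*}-\xi\ge2\xi$ $J$-neighbors in $W_{0,j}$.

Thus every node of $J$ has at least $(1-\theta_j)d-\xi$ neighbors, and at most
that many neighbors outside $W_{0,j}$. Counting edges gives Hall's condition for
the nodes outside $W_{0,j}$ on either side of $J$. By the theorems of Hall and of
Mendelsohn and Dulmage, one matching of $J$ covers all its nodes outside
$W_{0,j}$. It can be found fast, as $J$ is shallow. Add it to $M_j$, and cover the
remaining nodes by their half-edges. These half-edges belong to $A_0$, and they
are unused because the sets $W_{0,j}$ are disjoint.

After $k_*$ extensions, all edges of $H$ are used. What remains is a regular
subgraph of $A_0$, which we partition by K\H{o}nig's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use $2n^2$ as the bound on the number of nodes when defining $L$. If
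$\Delta<L^{c'}$, apply~\ref{k:ber}. Otherwise, by Lemma~\ref{lem:reduce}, we may
assume that $G$ is $\Delta$-regular and has no near-clique. Compute the reserve
of Lemma~\ref{lem:reserve}, and run the degree reduction, which succeeds w.h.p.\
by Lemma~\ref{lem:robust}. Partition the remaining graph together with $A_0$ by
Lemma~\ref{lem:absorb}. Partition each $A_i$, $i\ge1$, that was never added back
by K\H{o}nig's theorem.

We have now partitioned the $(\Delta+1)$-regular graph $G^+$ into perfect
matchings. There are exactly $\Delta+1$ of them, and their full edges are the
color classes of a proper edge coloring of $G$. The algorithm consists of
$\tO(1)$ fast subroutines, each stopped after its allotted time, and it succeeds
w.h.p. Since an edge coloring is locally checkable,~\ref{k:der} makes the
algorithm deterministic.
\end{proof}

\appendix
\section{Proofs Deferred from Section~\ref{sec:setup}}\label{app}

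\subsection{Removing the Near-Cliques}

Write $D=\Delta+1$, and let $e(S)$ count the full edges inside $S$. Then
$|\partial_{G^+}S|=D|S|-2e(S)$, so being a near-clique depends only on the graph
induced by $S$.

Let $S$ be a near-clique of size $s$. If $2\le s\le\Delta$, then
$|\partial S|\ge s(D+1-s)\ge2\Delta$, which is impossible. So $s\ge D$. Every node
has at least one half-edge in $G^+$, and we call one per node \emph{spare}. As
$\partial S$ contains $s$ spare half-edges, we have $D\le s<1.01D$, and
$\partial S$ has fewer than $0.01D$ other edges. In particular, each node of $S$
has at least $0.99D-1$ neighbors in $S$, and any two nodes of $S$ have a common
neighbor in $S$.

\begin{claim}\label{cl:extend}
Every proper $D$-coloring of the full edges of $\partial S$ extends to the edges
inside $S$.
\end{claim}

\begin{proof}
Color the non-spare half-edges at $S$ greedily. Let $K$ consist of the colors now
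used on $\partial S$, together with ten \emph{new} colors. Then $|K|<0.01D+10$.
Put $r=D-|K|$.

For each color of $K$ that is missing at an odd number of nodes of $S$, give this
color to the spare half-edge of a node that has no colored edge yet. Now each
color of $K$ appears on a number of edges of $\partial S$ that is congruent to
$s$ modulo $2$. So the number $u$ of uncolored spare half-edges satisfies
$u\equiv Ds-|K|s=rs\pmod2$. Also, $u\ge s-|K|\ge r$. If $s$ is even, color all
$u$ of them, and if $s$ is odd, color all but $r$ of them. In both cases we color
an even number. We do so in pairs, and spread the pairs evenly over the ten new
colors. The coloring stays proper.

Each color of $K$ is now missing at an even number of nodes of $S$, and this
number is at least $0.8D$. For each color of $K$ in turn, give it to a perfect
matching of uncolored full edges on those nodes. The matching exists by Dirac's
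theorem, because each node of $S$ is always joined by uncolored edges to all but
at most $0.03D+11$ nodes of $S$.

Every node of $S$ is left with exactly $r$ uncolored edges. If $s$ is odd, join
the $r$ uncolored half-edges to one new node. The uncolored edges now form a
simple $r$-regular graph of even order at most $1.01D+1$, where $r\ge0.99D-10$.
By~\ref{k:ch}, it can be colored with the $r$ colors outside $K$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
We first find a maximal family of disjoint near-cliques. Go through the layers of
a $4$-cover, and let each cluster greedily add near-cliques that meet it and
avoid those chosen so far. Near-cliques have diameter at most $2$, so the
clusters of a layer do not interfere.

Delete the edges inside the chosen sets, and call the result $G'$. We keep
$\Delta$ as the degree bound. By Claim~\ref{cl:extend}, a $D$-edge-coloring of
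$G'$ extends to $G$ in $O(1)$ rounds. Nodes of the chosen sets have degree less
than $0.01D$ in $G'$. So a near-clique of $G'$ would avoid these sets and be a
near-clique of $G$, contrary to maximality.

To make the graph regular, take $2\Delta$ copies of $G'$, indexed by
$\mathbb Z_\Delta\times\{0,1\}$. Join $(v,i,0)$ to $(v,i+j,1)$ for all $v$ and
$i$ and all $0\le j<\Delta-\deg_{G'}(v)$. The new graph is simple and
$\Delta$-regular, and each node $v$ can simulate its own copies. No added edge
lies in a triangle. A near-clique is connected and all its internal edges lie in
triangles, so it would be contained in one copy of $G'$. Hence there is none.
\end{proof}

\subsection{Sampling}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
Form a graph on $(V\times\{+1,-1\})\cup\{\infty\}$. A full edge $e=uv$ gives two
edges, one from $(u,+1)$ to $(v,-1)$ and one from $(u,-1)$ to $(v,+1)$. A
half-edge $e$ at $v$ gives an edge from each copy of $v$ to $\infty$. These edges
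have weight $p_e$.

Consider a nonempty node set that avoids $\infty$, and let $S$ be its projection
to $V$. Each edge of $\partial S$ has a lift that leaves the set. So all cuts of
the new graph have weight at least $L^6$. The cut of $S\times\{\pm1\}$ has weight
$2p(\partial S)$, and the cut of $\{(v,f_v):f_v\ne0\}$ has weight $\|f\|_p$.

By~\ref{k:cuts}, for each integer $a\ge1$, at most $n^{O(a)}$ sets $S$ or vectors
$f$ have $p(\partial S)$ or $\|f\|_p$ in the interval $[aL^6,(a+1)L^6)$. For each
of them, Bernstein's inequality bounds the failure probability by
$e^{-\Omega(\eps^2aL^6)}=e^{-\Omega(aL^2)}$. Summing over $a$ finishes the proof.
\end{proof}

\end{document}
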